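\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[Theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\title[Polynomial Minkowski bounds]{Polynomial Minkowski bounds for the zero loci of $\mathbb Z/2$ harmonic spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the zero locus of a $\mathbb Z/2$ harmonic spinor on a smooth $n$-manifold is $(n-2)$-rectifiable, and that its Minkowski content is bounded by a fixed power of the doubling index. In particular, critical sets of harmonic functions for smooth metrics obey a polynomial bound.
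\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
$\mathbb Z/2$ harmonic spinors arise as limits of divergent sequences in gauge theory \cite{T,HW}. Convergence can break down along the zero locus of the limit, so one wants to know how large this locus can be. In dimension $4$, Taubes \cite{T} showed that its Hausdorff dimension is at most $2$. Zhang \cite{Z} proved rectifiability and finiteness of the Minkowski content, by adapting the work of De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV} and of Naber and Valtorta \cite{NV1}. Both \cite{T} and \cite{Z} assume a growth condition at the zeros. Li, Parise and Zhang \cite{LPZ} recently showed that this condition is automatic in every dimension, and that the branching locus is smooth near points of frequency $1/2$. In general it can contain a Cantor set of singular points \cite{CH}.

The Minkowski bounds in \cite{Z,DMSV} rest on compactness arguments, and give no rate in terms of the frequency. Finding the rate is a well-known problem even for the single-valued spinor $df$, where $f$ is a harmonic function and the zero locus is the critical set. Lin \cite{Lin} conjectured that the $(n-2)$-dimensional measure is $O(\Lambda^2)$, where $\Lambda$ is the frequency. Naber and Valtorta \cite{NV2} proved the bound $C^{\Lambda^2}$. For Euclidean harmonic functions, Shen and Zhuge \cite{SZ} obtained $\Lambda^2\log^2\Lambda$. Foster, Greilhuber, Jiang and Wang \cite{FGJW} then obtained $\Lambda^2$, also for analytic metrics. These last two proofs use analyticity. This tool is unavailable for smooth metrics, where \cite{NV2} is the best bound that we know of. It is also unavailable for two-valued spinors, even in Euclidean space.

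This article proves a polynomial bound which covers both situations. It is a codimension two counterpart of Logunov's polynomial bound for nodal sets \cite{Log}.

\subsection{Statement of results}
Let $X$ be a connected smooth Riemannian manifold of dimension $n\ge3$. Let $\V$ be a smooth Clifford bundle on $X$, with Clifford multiplication $\gamma$, compatible metric connection $\nabla$, and Dirac operator $D$. The ball with center $x$ and radius $r$ is written $B_x(r)$.

\begin{Definition}
A $\mathbb Z/2$ harmonic spinor is a continuous two-valued section $U=[\![u]\!]+[\![-u]\!]$ of $\V$, not identically zero, with the following properties. Off the zero locus $Z$, the local branches $u$ are smooth and satisfy $Du=0$. The function $|\nabla u|^2$, extended by zero to $Z$, is locally integrable on $X$.
\end{Definition}

\begin{Theorem}[Zhang \cite{Z}]
Let $n=4$, and suppose that for some $\epsilon>0$ one has $\int_{B_x(r)}|u|^2=O(r^{4+\epsilon})$ at each $x\in Z$. Then $Z$ is $2$-rectifiable. The $r$-neighborhood of a compact subset of $Z$ has volume $O(r^2)$, with a constant depending on $U$ and the subset.
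\end{Theorem}

Our main result holds in all dimensions and controls the dependence on $U$.

\begin{Theorem}\label{main}
There are constants $A$ and $C$, depending only on $n$ and the rank of $\V$, with the following property. Let $x_0\in X$, and let $R>0$ be sufficiently small in terms of the geometry of $X$ and $\V$ near $x_0$. For a $\mathbb Z/2$ harmonic spinor $U$, put
\[
\Lambda=2+\log\frac{\int_{B_{x_0}(4R)}|u|^2}{\int_{B_{x_0}(R)}|u|^2}.
\]
Then for every $r\in(0,R]$,
\begin{equation}\label{e:main}
\operatorname{Vol}\{x:\dist(x,Z\cap B_{x_0}(R))<r\}\le C\Lambda^A R^{n-2}r^2 .
\end{equation}
Moreover, $Z$ is $(n-2)$-rectifiable.
\end{Theorem}

Taking $D=d+d^*$ and $u=df$ gives the following.

\begin{Corollary}
Let $f$ be a nonconstant harmonic function on a smooth Riemannian manifold, let $R$ be as above, and define $\Lambda$ using $u=df$. Then
\[
\mathcal H^{n-2}(\{df=0\}\cap B_{x_0}(R))\le C(n)\Lambda^{A(n)}R^{n-2}.
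\]
\end{Corollary}

\begin{remark}
We do not determine the best exponent, and ours is large. The functions $\cos(kx_1)\cos(kx_2)e^{\sqrt2kx_3}$ show that $A\ge2$. One would like to have $A=2$, but the preprint \cite{OAI} rules this out for $n\ge7$. It constructs a smooth closed $5$-manifold $M$ with eigenfunctions $-\Delta\varphi=k^2\varphi$ whose nodal measure exceeds $k^{1+\epsilon}$, for a fixed $\epsilon>0$ and arbitrarily large $k$. The harmonic function $\varphi(x)\sin(kt)e^{\sqrt2ks}$ on $M\times\R^2$ is critical wherever $\varphi=\sin kt=0$. On some ball of fixed size this set has measure at least $ck^{2+\epsilon}$, while $\Lambda=O(k)$ by the doubling estimate of \cite{DF}. Nothing else below uses \cite{OAI}. Whether $A=2$ holds for two-valued spinors with analytic data remains open.
\end{remark}

As in \cite{Log}, we measure a drop of the frequency relative to its size. A Carleman estimate (section \ref{s:carl}) shows that most zeros with a small relative drop lie near a plane, with constants independent of the frequency (section \ref{s:planes}). It also shows that zeros away from such a plane have much smaller frequency (section \ref{s:off}). A Reifenberg-type lemma which counts holes (section \ref{s:pack}) turns these two facts into \eqref{e:main}.

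\section{$\mathbb Z/2$ harmonic spinors as limits of smooth sections}
Put $d=n-2$; a \emph{plane} always means an affine $d$-plane. Rescale so that $R=1$. The smallness of $R$ means that on $B_{x_0}(10)$ the injectivity radius is large, and the curvatures of $X$ and $\V$ are small together with finitely many derivatives. Unless stated otherwise, $C$, $c$, $O(\cdot)$ and $\lesssim$ involve constants depending only on $n$ and the rank of $\V$. Inner products are real.

On $X-Z$, regard $u$ as a section of $\V$ twisted by a real line bundle. The following approximation is that of \cite{T,Z}. Take a smooth $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $u_\delta=\chi(|u|/\delta)u$. This section is smooth and vanishes near $Z$, and $|\nabla(u-u_\delta)|\lesssim|\nabla u|\mathbf 1_{|u|\le2\delta}$. Hence $u_\delta\to u$ in $W^{1,2}_{loc}$ and $Du_\delta\to0$ in $L^2_{loc}$. In particular $U$ is a Sobolev two-valued section in the sense of \cite{DS}.

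\begin{Lemma}\label{l:weak}
Let $Q=\nabla_Y+\varphi$, where the vector field $Y$ and the function $\varphi$ are smooth and compactly supported. Then $\int\langle D^2u_\delta,Qu_\delta\rangle\to0$ as $\delta\to0$.
\end{Lemma}
\begin{proof}
The integral equals $\int(\varphi-\frac12\dv Y)|Du_\delta|^2+\langle Du_\delta,[D,Q]u_\delta\rangle$, and $[D,Q]$ has order one.
\end{proof}

With the Weitzenb\"ock formula $D^2=\nabla^*\nabla+\mathcal R$, this gives
\begin{gather}
\int\varphi|\nabla u|^2+\langle u,\nabla_{\nabla\varphi}u\rangle+\varphi\langle\mathcal Ru,u\rangle=0,\label{e:outer}\\
\int2\langle\nabla_iu,\nabla_ju\rangle\nabla_iY^j-|\nabla u|^2\dv Y=O\Big(\int|Y||u||\nabla u|\Big).\label{e:inner}
\end{gather}

\section{Frequency functions}
Define
\[
H(x,r)=\int_{\partial B_x(r)}|u|^2,\qquad h=r^{1-n}H,\qquad N(x,r)=\frac rH\int_{B_x(r)}|\nabla u|^2+\langle\mathcal Ru,u\rangle .
\]
Radial test fields in \eqref{e:outer} and \eqref{e:inner} give the standard facts that $H>0$, $N\ge-Cr^2$, and
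\begin{gather}
\partial_r\log h=2N/r+O(r),\label{e:h}\\
\partial_rN\ge\frac2{rH}\int_{\partial B_x(r)}|r\nabla_ru-Nu|^2-Cr(1+N);\label{e:N}
\end{gather}
see \cite[Section 3]{T}, or \cite[Section 2]{LPZ} for all dimensions. Let $x\in B_{x_0}(1)$. Since $B_{x_0}(1)\subset B_x(2)$ and $B_x(3)\subset B_{x_0}(4)$, it follows that $N(x,r)\lesssim\Lambda$ for $r\le2$.

The next lemma replaces the growth assumption. It also follows from the H\"older estimate of \cite{LPZ}; we include a direct proof.

\begin{Lemma}\label{l:gap}
There is $c_0>0$ such that $\lim_{r\to0}N(x,r)\ge2c_0$ for all $x\in Z\cap B_{x_0}(1)$.
\end{Lemma}
\begin{proof}
Put $E(r)=rH^{-1}\int_{B_x(r)}|\nabla u|^2+r^{1/2}$. We claim that for some $\theta,\eta>0$, the bound $E(r)\le\eta$ implies $E(\theta r)\le E(r)/2$. Given this, if $\lim N<\eta/2$ then $\int_0N\,dr/r$ converges. Then $h$ has a positive limit, and $x\notin Z$.

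Rescale $B_x(r)$ to the unit ball, normalize $h=1$, and trivialize $\V$ by radial parallel transport. Write $e^2=E(r)$. The data are flat up to errors $O(r)=O(e^4)$. For a vector $a$ in the fiber with $|a|\approx1$, put $d_a=\dist(u,\{a,-a\})$. Let $\zeta$ be an odd cutoff function on the fiber, equal to $1$ on $B_a(|a|/2)$ and supported in $B_{\pm a}(3|a|/4)$.

The Dirac equation gives $\langle u,\nabla_iu\rangle=\sum_{j\ne i}\langle u,\gamma_i\gamma_j\nabla_ju\rangle$. The functions $\omega_{ij}=\zeta(u)\langle a,\gamma_i\gamma_ju\rangle$, $i\ne j$, are single-valued and antisymmetric in $i,j$. Hence the vector field $\sum_j\partial_j\omega_{ij}$ is divergence free. Up to the errors above, it differs from $\langle u,\nabla_iu\rangle$ by $O(d_a|\nabla u|)$. Subtracting it in \eqref{e:outer} gives
\begin{equation}\label{e:cacc}
\int_{B(\theta)}|\nabla u|^2\lesssim\theta^{-2}\int_{B(2\theta)}d_a^2+C_\theta e^4 .
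\end{equation}

Suppose that the claim fails for a small fixed $\theta$ along a sequence with $e\to0$. The Sobolev--Poincar\'e inequality for two-valued maps \cite[Proposition 2.12]{DS} provides $a$ with $|a|\approx1$ and $\|d_a\|_{L^{2n/(n-2)}}\lesssim e$. The set $G=\{d_a>|a|/2\}$ has measure $O(e^2)$, so $\int_G(1+d_a^2)=O(e^2)$ and $\int_Gd_a^2=o(e^2)$. In fact $|G|\lesssim\int_Gd_a^2=o(e^2)$. The section $v=\zeta(u)u$ is single-valued, $(v-a)/e$ is bounded in $W^{1,2}$, and $\|Dv\|_{L^1}\lesssim\int_G|\nabla u|=o(e)$. So a subsequence of $(v-a)/e$ converges in $L^2$ to a harmonic spinor $w$ of bounded norm. For $a'=a+ew(0)$ we obtain $\int_{B(2\theta)}d_{a'}^2\le C\theta^{n+2}e^2+o(e^2)$. Since $h(x,\theta r)\to1$, inequality \eqref{e:cacc} gives $E(\theta r)\le(C\theta^2+\theta^{1/2}+o(1))e^2$. This is a contradiction.
\end{proof}

Put $Z_1=Z\cap B_{x_0}(1)$, $r_*=c\Lambda^{-100}$, and
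\[
\I(x,r)=N(x,r)+r^{1/10}.
\]
Multiply $\Lambda$ by a constant and take $c$ small. For $x\in Z_1$ and $r\le r_*$, the function $\I$ is then increasing in $r$, and $c_0\le N\le\I\le\Lambda$. Working below the scale $r_*$ will cost only a power of $\Lambda$.

We fix some constants. Choose $S_0$ and a smooth function $\Psi\ge0$ supported in $(1-S_0,S_0-1)$, with $\Psi\ge1$ on $[-1,1]$ and $\Psi''\ge-\Psi/2$. A multiple of a wide dilate of $\exp(-1/(1-t^2))$ will do. Put
\[
S=2S_0+10,\qquad I_\pm=\pm[1,2S_0+1],\qquad\rho=2^{-10},\qquad K=10e^{S+2}/\rho .
\]

\begin{Definition}
Fix a level $\lambda\in[c_0,\Lambda]$. For $Kr\le r_*$, let $W(x,r)=\I(x,Kr)-\I(x,r/K)$. A point $x\in Z_1$ is $\delta$-pinched at scale $r$ if
\[
\lambda/2\le\I(x,r/K),\qquad\I(x,Kr)\le\lambda,\qquad W(x,r)\le\delta\lambda .
\]
\end{Definition}

Since $W\gtrsim r^{1/10}$, the existence of such a point implies
\begin{equation}\label{e:small}
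r\lesssim\delta\Lambda^{-10}.
\end{equation}
This makes the curvature errors below negligible.

Let $p$ be $\delta$-pinched at scale $r$. Use normal coordinates $y$ centered at $p$, with $r$ as the unit of length; any unit between $\rho r/4$ and $3r$ works equally well. Write
\[
y=e^\sigma\omega,\quad|\omega|=1,\qquad z=y/|y|^2 .
\]
We work on the shell $|\sigma|\le S$, and $\int_I$ denotes integration over $\{\sigma\in I\}$. For a $\delta$-pinched point $x$ with $|x|\le e^{-S}/100$, put
\[
\nu_x=\I(x,r),\qquad m_x(y)=\frac{|y-x|^{-2\nu_x}}{h(x,r)},\qquad c_x=\log\frac{h(p,r)}{h(x,r)} .
\]
Also put $\nu=\nu_p$ and $dP=|u|^2m_p\,dy$. By \eqref{e:h}, for every interval $I\subset[-S-1,S+1]$ of length at least $1$,
\begin{equation}\label{e:mass}
\int_I|u|^2m_x=e^{O(1+\delta\lambda)} .
\end{equation}
We have $m_x/m_p=\exp(c_x-2(\nu_x-\nu)\sigma+O(\lambda|x|))$. Applying \eqref{e:mass} on $[1,2]$ and $[-2,-1]$ therefore gives
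\begin{equation}\label{e:compare}
|\nu_x-\nu|+|c_x|\lesssim1+\delta\lambda+\lambda|x| .
\end{equation}
If $\delta\lambda\le1$, then \eqref{e:outer} and \eqref{e:N} give
\begin{equation}\label{e:homog}
\int|\nabla u|^2m_x\lesssim\lambda^2,\qquad\int|\nabla_{y-x}u-\nu_xu|^2m_x\lesssim\delta\lambda .
\end{equation}

\begin{Lemma}\label{l:nondeg}
For each $c_1>0$ there is $c_2>0$ with the following property. Let $x$ be $\delta$-pinched with $\delta\lambda\le c_2$. Let $\Gamma$ be the part of a cone with vertex $x$ on which $|\log|y-x||\le S-1$, and suppose that $\int_\Gamma|u|^2m_x\ge c_1$. Then for every $b\in\R^n$, every linear hyperplane contains a unit vector $e$ with
\[
\|\nabla_eu-(b\cdot e)u\|_{L^2(\Gamma,m_x)}\ge c_2\lambda .
\]
\end{Lemma}
\begin{proof}
Suppose that this fails for a hyperplane with unit normal $e_n$. We may assume $b\perp e_n$. The Dirac equation gives $\nabla_{e_n}u=\gamma(e_n)\gamma(b)u$ up to an error of norm $O(c_2\lambda)$, and $\gamma(e_n)\gamma(b)$ is skew. Pairing $\nabla_{y-x}u$ with $u$ and using \eqref{e:homog}, we get
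\[
\int_\Gamma|\nu_x-b\cdot(y-x)|\,|u|^2m_x\lesssim c_2^{1/2}\lambda .
\]
By \eqref{e:homog} again, $|u|m_x^{1/2}$ is within $O(c_2^{1/2})$ in $L^2(\Gamma)$ of a function that is constant on rays. On each ray, $|\nu_x-b\cdot(y-x)|\gtrsim\lambda$ on a set of length $\gtrsim1$. So the left side is $\gtrsim c_1\lambda$ when $c_2$ is small, a contradiction.
\end{proof}

\section{A Carleman estimate}\label{s:carl}
For a function $w$ on $\R\times S^{n-1}$ and a unit vector $\xi$ tangent to the sphere, put
\[
\cL_\xi w=\partial_\sigma^2w+\Hess w(\xi,\xi).
\]
This operator annihilates $\sigma$ and the components of $z$. The next proposition is a maximum principle for the measure $P$. Its proof is the classical positive commutator argument. Carleman estimates for multivalued maps were first obtained from variational identities in \cite{HS}.

\begin{Proposition}\label{p:carl}
For each $B\ge1$ there are $\tau_0,C>0$ with the following property. Let $\nu^{-1/2}\le\tau\le\tau_0$ and $\kappa=\nu\tau^2$. Let $I\subset[-S,S]$ be an interval of length at least $4$, and let $I'$ be the part of $I$ within distance $1$ of its ends. Let $w,q$ be smooth functions on $I\times S^{n-1}$ with
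\[
|\nabla^jw|\le B\kappa\tau^{-j}\ \ (1\le j\le4),\qquad|\nabla\partial_\sigma w|+|q|\le B\kappa/\tau,\qquad\|q\|_{C^2}\le B\nu^2 .
\]
If $\cL_\xi w\ge-q$ for all $\xi$, then
\[
\int_Ie^{2w}dP\le e^{C\kappa}\Big(\int_{I'}e^{2w}dP+\int_Iq_+e^{2w}dP\Big).
\]
\end{Proposition}
\begin{proof}
Multiply the rescaled metric by $|y|^{-2}$. The result is the round cylinder up to a smooth error $O(r)$, and $r\nu\lesssim1$. Let $\Delta=-\nabla^*\nabla$ in this metric, and put $f=|y|^{d/2}u$. By the conformal transformation law, $\Delta f$ is a bounded endomorphism applied to $f$. Up to normalization, $P$ is comparable to $|f|^2e^{-2\nu\sigma}$.

Let $\psi=\nu\sigma-w$. Let $\chi(\sigma)$ be a cutoff equal to $1$ on $I-I'$, with $\chi'$ supported in the interior of $I'$. For $F=e^{-\psi}\chi f$ we have
\[
\Delta F+|\nabla\psi|^2F+\cT F=G,\qquad\cT F=2\nabla_{\nabla\psi}F+(\Delta\psi)F,
\]
where $G$ collects the bounded potential and the cutoff terms. By \eqref{e:outer},
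\[
\|G\|^2\lesssim\|F\|^2+\nu^2\int_{I'}e^{2w}dP .
\]
We pair this equation with $\cT F$, and with $aF$ for a function $a$. Both pairings are justified by working with $u_\delta$ and applying lemma \ref{l:weak}. Integration by parts gives
\begin{multline}\label{e:c1}
\|\cT F\|^2-2\int\big[\Hess\psi(\nabla F,\nabla F)+\Hess\psi(\nabla\psi,\nabla\psi)|F|^2\big]\\
=\langle G,\cT F\rangle-\frac12\int(\Delta^2\psi)|F|^2+O(\nu\|F\|\|\nabla F\|),
\end{multline}
\begin{equation}\label{e:c2}
\int a\big(|\nabla F|^2-|\nabla\psi|^2|F|^2\big)=\frac12\int(\Delta a)|F|^2+\langle\cT F-G,aF\rangle .
\end{equation}

Put $\mathcal E=\kappa\nu^2\|F\|^2+\|G\|^2$, and note that $\kappa\ge1$ and $\kappa/\tau=\nu\tau$. Since $\cT$ is skew, \eqref{e:c2} with $a=1$ gives $\kappa\|\nabla F\|^2\lesssim\mathcal E$. The definition of $\cT$ gives
\[
\|\nabla_\sigma F\|\lesssim\nu^{-1}\|\cT F\|+\tau\|\nabla F\|+\|F\| .
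\]
Now take $a=q+\partial_\sigma^2w$. The hypotheses imply $|a|\lesssim\nu\tau$ and $|\Delta a|+|\Delta^2\psi|\lesssim\nu^2$, as well as
\begin{align*}
-\Hess\psi(\nabla F,\nabla F)&\ge-a|\nabla F|^2-C\nu\tau|\nabla_\sigma F||\nabla F|-C|\nabla F|^2,\\
-\Hess\psi(\nabla\psi,\nabla\psi)&=\nu^2\partial_\sigma^2w+O(\kappa\nu^2),\\
a|\nabla\psi|^2&=a\nu^2+O(\kappa\nu^2).
\end{align*}
Substitute these and \eqref{e:c2} into \eqref{e:c1}. By Cauchy's inequality, all the error terms together are at most $\frac12\|\cT F\|^2+C\mathcal E$. Hence $-\nu^2\int q|F|^2\le C\mathcal E$, that is,
\[
-\int q|F|^2\le C_1\kappa\|F\|^2+C\int_{I'}e^{2w}dP .
\]
Let $C_1$ be the constant belonging to $2B$, and apply this inequality to $w+C_1\kappa\sigma^2$ and $q-2C_1\kappa$. These satisfy the hypotheses with $2B$ when $\tau_0$ is small. The proposition follows.
\end{proof}

We will only use values of $B$ bounded by a fixed constant, and we fix a small $\tau_0$ accordingly.

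\section{Approximation by planes}\label{s:planes}
In the statements of this section and the next, planes and balls refer to one fixed normal chart of radius $O(r_*)$. Passing to normal coordinates centered at $p$ carries a plane to within $O(s^2)$ of a plane, on a ball of radius $s$ around $p$. This error is negligible by \eqref{e:small}.

Let $\tau_\lambda$ be the least power of $2$ that is at least $\min(2\lambda^{-1/2},\tau_0/2)$.

\begin{Proposition}\label{p:plane}
For each $\theta>0$ there is $C_\theta$ with the following property. Let $0<\tau\le1$ and $r=s/\max(\tau,\tau_\lambda)$. Let $E$ be a finite set in a ball of radius $100s$, whose points are $\tau^2$-pinched at scale $r$. Let $\mu$ be a measure with $\mu(B_x(s'))\lesssim(s')^d$ for all $x$ and all $s'\ge\tau s$. Then there is a plane $L$ such that
\[
\mu\{x\in E:\dist(x,L)>C_\theta\tau s\}\le\theta s^d .
\]
\end{Proposition}

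The point is that $C_\theta$ is independent of $\lambda$. For the next two lemmas, assume that $2\lambda^{-1/2}\le\tau\le\tau_0$, and that $E$ is a set of $\tau^2$-pinched points of diameter $O(\tau)$ in the rescaled coordinates centered at $p\in E$. Put $\kappa=\nu\tau^2\ge1$. By \eqref{e:compare}, $|\nu_x-\nu|\lesssim\nu\tau$ for $x\in E$. So the measure
\[
dP_x=\exp\big(2\nu x\cdot z-2(\nu_x-\nu)\sigma+c_x\big)\,dP
\]
agrees with $|u|^2m_x\,dy$ up to a factor $e^{O(\kappa)}$. By \eqref{e:mass}, it gives mass $e^{O(\kappa)}$ to each shell of width at least $1$. The exponent is annihilated by $\cL_\xi$, and its derivatives are $O(\nu\tau)$. Hence proposition \ref{p:carl} also holds for $P_x$, and for $e^{2\nu v\cdot z}P_x$ when $|v|\lesssim\tau$. Define
\[
\Phi_x^I(v)=\frac1\kappa\log\int_Ie^{2\nu v\cdot z}dP_x,\qquad\Phi_x=\Phi_x^{[-S,S]} .
\]
These functions are convex, with Lipschitz constant $O(\tau^{-2})$.

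\begin{Lemma}\label{l:oneside}
Let $x\in E$, $|v|\lesssim\tau$, $0<t\le1$ and $G\ge1$. If $\Phi_x(-tv)\le G$, then $\Phi_x^{I_\pm}(v)\ge-C(G/t)^{1/3}$.
\end{Lemma}
\begin{proof}
Let $I$ be $I_+$ or $I_-$. Put $a=-\Phi_x^I(v)$ and $T=e^{-S}a/8$. We may assume $T\ge1$, and the Lipschitz bound gives $T\lesssim1/\tau$. Put $\ell=\omega\cdot v/\tau^2$, so that $\nu v\cdot z=\kappa e^{-\sigma}\ell$. The definition of $a$ gives
\begin{equation}\label{e:tail}
\int_{I\cap\{\ell\ge-T\}}\exp(2e^{-S}\kappa\ell_+)\,dP_x\le e^{-a\kappa/2}.
\end{equation}
Fix a smooth convex increasing function $g$, equal to $|s|^{-1/2}$ for $s\le-1$ and affine for $s\ge0$. Translate $\Psi$ to the midpoint of $I$, and for a small constant $c$ put
\[
w=c\kappa T\,\Psi(\sigma)g(\ell/T),\qquad q=c\kappa T\big[\Psi\cdot(\ell/T)\,g'(\ell/T)-\Psi''g(\ell/T)\big].
\]
These satisfy the derivative bounds of proposition \ref{p:carl}. Since $g''\ge0$ and $\Hess\ell(\xi,\xi)=-\ell$, we have $\cL_\xi w\ge-q$. Where $\ell\le-T$, we have $q=-c\kappa T(\Psi/2+\Psi'')g\le0$. Elsewhere $w+|q|\lesssim c\kappa(T+\ell_+)$. Also $w=0$ on $I'$. So for small $c$, the proposition and \eqref{e:tail} give $\int_Ie^{2w}dP_x\le e^{C\kappa}$.

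Let $I_0$ be the middle part of $I$ of length $2$, and let $B=T+CG/t$. By Chebyshev's inequality, the set $\{\ell<-B\}$ has $P_x$-measure at most $\exp(\kappa G-2te^{-S}\kappa B)$. For large $C$, this is at most half the mass of the shell $\{\sigma\in I_0\}$. On the rest of that shell, $w\ge c\kappa T(T/B)^{1/2}$. Therefore $T^3\lesssim B$, and so $T^3\lesssim G/t$.
\end{proof}

For $E'\subset E$, let $T(E')$ be the least number $T\ge1$ such that
\[
\Phi_x^{I_\pm}(x'-x)\ge-T\qquad\text{for all }x\in E',\ x'\in\conv E' .
\]

\begin{Lemma}\label{l:defect}
Let $T=T(E')$. Then:
\begin{enumerate}
\item $T\lesssim\tau^{-1/3}$.
\item $|\nu_x-\nu_{x'}|+|c_x-c_{x'}|\lesssim T\kappa$ for $x,x'\in E'$, and $\Phi_x(x'-x)\lesssim T$ for $x\in E'$, $x'\in\conv E'$.
\item $\conv E'$ lies within $CT\tau^2$ of a plane.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (1) is lemma \ref{l:oneside} with $t=1$ and $G=C/\tau$. For (2), note that
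\[
e^{2\nu(x'-x)\cdot z}dP_x=\exp\big(2(\nu_{x'}-\nu_x)\sigma+c_x-c_{x'}\big)\,dP_{x'} .
\]
Integrate over that one of $I_\pm$ on which $(\nu_{x'}-\nu_x)\sigma\le0$. This gives $2|\nu_{x'}-\nu_x|\le c_x-c_{x'}+CT\kappa$. Exchanging $x$ and $x'$ proves the first bound. The second follows from the same identity for $x'\in E'$, and then by convexity.

For (3), by John's ellipsoid theorem it suffices to show that if $\conv E'$ contains an $(n-1)$-dimensional disk of radius $\beta\tau^2$, then $\beta\lesssim T$. Let $x'$ be the center of the disk, and let a prime on a vector $z,\omega,\xi$ denote its projection to the hyperplane parallel to the disk. Fix $x\in E'$ and put $dP'=e^{2\nu(x'-x)\cdot z}dP_x$. Then $\int_{I_+}dP'\ge e^{-T\kappa}$. Applying (2) at the ends of the axes of the disk gives, for small $c$,
\[
\int e^{2c\beta\kappa|z'|^2}dP'\le e^{CT\kappa}.
\]
Since $\omega$ and $\xi$ are orthonormal,
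\[
\cL_\xi|z'|^2=2e^{-2\sigma}(|\omega'|^2+|\xi'|^2)\ge2e^{-2S}.
\]
As $\beta\lesssim1/\tau$, proposition \ref{p:carl} applies on $[-S,S]$ to $w=c\beta\kappa(|z'|^2-e^{-2S}\sigma^2)$ and $q=0$. It gives
\[
2ce^{-2S}\beta\kappa\big[(S-1)^2-(2S_0+1)^2\big]\le CT\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of proposition \ref{p:plane}]
We may assume $\tau\le\tau_0$. For now, also assume $2\lambda^{-1/2}\le\tau_0/2$. We use the two lemmas with $\hat\tau=\max(\tau,\tau_\lambda)$ in place of $\tau$.

\textbf{Step 1.} We claim that for every large $t$ there is $E'\subset E$ with $T(E')\le t$ and $\mu(E-E')\lesssim s^d/t$.

Start with $E_0=E$, and suppose that $T_j=T(E_j)>t$. Let $L$ be the plane given by lemma \ref{l:defect}(3) for $E_j$, let $\pi$ be the projection onto $L$, and let $\mathcal C=\pi(\conv E_j)$. Obtain $E_{j+1}$ by removing the points $x$ with $\dist(\pi x,L-\mathcal C)\le\hat\tau/T_j$. The set $\mathcal C$ is convex, of diameter $O(\hat\tau)$. Also $T_j\hat\tau^2\lesssim\hat\tau/T_j$ by lemma \ref{l:defect}(1). So the removed points are covered by $O(T_j^{d-1})$ balls of radius $\hat\tau/T_j\ge\hat\tau^2$. Their mass is $O(s^d/T_j)$.

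Let $x\in E_{j+1}$ and $v\in\conv E_j-x$. For small $c$, the point $x-cv/T_j$ projects into $\mathcal C$, and hence is within $CT_j\hat\tau^2$ of $\conv E_j$. Lemma \ref{l:defect}(2) and the Lipschitz bound give $\Phi_x(-cv/T_j)\lesssim T_j$. By lemma \ref{l:oneside}, $T_{j+1}\le CT_j^{2/3}\le T_j/2$. Summing the removed masses proves the claim.

\textbf{Step 2.} Fix $t$ so that $\mu(E-E')\le\theta s^d$. From now on constants may depend on $\theta$. In the original units, $E'$ lies within $C\hat\tau s$ of a plane. This finishes the proof if $\lambda\tau^2$ is bounded below. So assume that $\lambda\tau^2$ is small. Then $\hat\tau=\tau_\lambda$ and $\kappa\approx1$.

Take $x_1,\dots,x_n\in E'$. For $i<n$ put $v_i=x_i-x_n$ and $Y_i=e^{2\nu v_i\cdot z}$, and let $Y=\prod_iY_i^{1/n}$. With respect to $P_{x_n}$ we have $\int Y_i\lesssim1$ by lemma \ref{l:defect}(2). We also have $\int_{I_+}Y\gtrsim1$, because the barycenter of the $x_i$ lies in $\conv E'$. H\"older's inequality gives
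\[
\int_{\{Y_i<\epsilon\}}Y\lesssim\epsilon^{1/n},\qquad\int Y^{n/(n-1)}\lesssim1 .
\]
Hence for a small fixed $\epsilon$, the set $\{\sigma\in I_+,\ \min_iY_i\ge\epsilon\}$ has mass $\gtrsim1$. Let $\Gamma$ be the cone over this set with vertex $x_n$, truncated as in lemma \ref{l:nondeg}. Since $\nu\hat\tau^2\lesssim1$, we have $Y_i\gtrsim1$ on $\Gamma$. Thus $m_{x_i}\gtrsim m_{x_n}$ on $\Gamma$, by lemma \ref{l:defect}(2).

\textbf{Step 3.} As in \cite{DMSV,Z}, subtract the relations \eqref{e:homog} for $x_n$ and $x_i$. This gives
\[
\|\nabla_{v_i}u-(\nu_{x_n}-\nu_{x_i})u\|_{L^2(\Gamma,m_{x_n})}\lesssim\tau\lambda^{1/2}.
\]
By lemma \ref{l:nondeg}, the least singular value of the matrix $(v_1,\dots,v_{n-1})$ is $O(\tau\lambda^{-1/2})=O(\tau\hat\tau)$. Apply this to $d+1$ points of $E'$ spanning a simplex of maximal volume, together with any other point of $E'$. It follows that $E'$ lies within $C\tau\hat\tau$ of a plane. In the original units this distance is $C\tau s$.

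It remains to treat $2\lambda^{-1/2}>\tau_0/2$. Then $\lambda\approx1$, and the statement is trivial unless $\tau$ is small. All the weights $m_x$ are comparable by \eqref{e:compare}. So step 3 applies with $E'=E$ and with the full cone.
\end{proof}

\section{Zeros away from an approximate spine}\label{s:off}

\begin{Proposition}\label{p:off}
There are $a,\alpha_0\in(0,1)$ with the following property. Let $\alpha\le\alpha_0$, let $L$ be a plane, and let $y_0\in Z_1$ satisfy $\rho r/4\le\dist(y_0,L)\le3r$. Suppose that every point of $L$ within $\dist(y_0,L)/10$ of the projection of $y_0$ lies within $3\alpha r$ of a point that is $\alpha$-pinched at scale $r$. Then $\I(y_0,\alpha r)\le\alpha^a\lambda$.
\end{Proposition}
\begin{proof}
Project $y_0$ to $L$ orthogonally with respect to the metric at $y_0$, and let $p$ be a pinched point within $3\alpha r$ of the result. Use normal coordinates at $p$ with unit $\dist(y_0,L)$. There is an orthogonal splitting $y=(y^\parallel,y^\perp)\in\R^d\times\R^2$ such that $|y_0^\parallel|\lesssim\alpha$ and $1/2\le|y_0|\le2$, and such that each point of $\R^d\cap B(1/20)$ is within $O(\alpha)$ of an $\alpha$-pinched point. Let $e_1,\dots,e_d$ be the standard basis of $\R^d$, and let $\vartheta$ be the angle of $y^\perp$. Put $Q=2+\lambda$, and let $M$ be a large constant.

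\textbf{Case 1: $\alpha\le Q^{-M}$.} We show that this case cannot occur. Write $F\prec G$ if $|F|\le Q^CG$ with $C$ independent of $M$. Put $b=\alpha^{1/4}$, and take norms in $L^2(m_p)$.

Choose pinched points $x_i=be_i+O(\alpha)$. Their weights are comparable to $m_p$ by \eqref{e:compare}. So \eqref{e:homog} provides numbers $\beta_i\prec1$ with
\[
\|\nabla_yu-\nu u\|\prec b,\qquad\|\nabla_{e_i}u-\beta_iu\|\prec b .
\]
Let $\mathcal X=y\cdot\nabla+n+2\nu$ and $\mathcal Y_i=\partial_i+2\beta_i$. For test functions $\varphi\prec m_p$ supported in the shell, integration by parts gives
\[
\int|u|^2\mathcal X\varphi\prec b,\qquad\int|u|^2\mathcal Y_i\varphi\prec b .
\]
Take $\varphi=\chi(\sigma)|y|^{-n}m_p$ for a fixed cutoff $\chi$. Since $[\mathcal Y_i,\mathcal X]=\partial_i$, we get $\int|u|^2\partial_i\varphi\prec b$. Hence $\beta_i\prec b$, and $\|\nabla_{e_i}u\|\prec b$. Next, integrate the identity
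\[
\sum_{i\le d}\partial_i(y_i\varphi)=d\cdot\varphi-(2\nu+n)|\omega^\parallel|^2\varphi+\mathcal X(|\omega^\parallel|^2\varphi)
\]
against $|u|^2$. It shows that the mean of $(2\nu+n)|\omega^\parallel|^2$ with respect to $|u|^2\varphi$ is at most $d+1/2$ when $M$ is large. By Markov's inequality, the region
\[
\Omega=\{|\sigma|\le S,\ (2\nu+n)|\omega^\parallel|^2\le n-1\}
\]
has $P(\Omega)\gtrsim1$.

On $\Omega$ we have $|y^\perp|\approx|y|$ and $|y^\perp|^\nu\approx|y|^\nu$. The bounds above give $\|\nabla_{y^\perp}u-\nu u\|\prec b$. By the Dirac equation, the angular derivative of $u$ on $\Omega$ is then a skew endomorphism applied to $u$, up to an error of norm $\prec b$. Therefore the function $G=|u||y^\perp|^{-\nu}h(p,r)^{-1/2}$ satisfies $\|\nabla G\|_{L^2(\Omega)}\prec b$ and $\|G\|_{L^2(\Omega)}\approx1$. The region $\Omega$ is the product of an interval, a circle and a ball, so its Poincar\'e constant is $\prec1$. Thus the $L^2(\Omega)$ distance from $G$ to a constant $G_0\gtrsim1$ is $\prec b$.

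Let $s=c/Q$. The ball $B_{y_0}(3s)$ lies in $\Omega$, and $|y^\perp|^\nu$ varies on it by a factor $1+O(c)$. For small $c$ and large $M$, it follows that
\[
\int_{B_{y_0}(2s)}|u|^2<2^{n+c_0}\int_{B_{y_0}(s)}|u|^2 .
\]
This contradicts \eqref{e:h}, because $N(y_0,\cdot)\ge c_0$.

\textbf{Case 2: $\alpha>Q^{-M}$.} Now $\lambda$ is large. Put $\tau=\max(\alpha^{1/2},2\lambda^{-1/2})$, so that $\tau\lesssim\alpha^{1/(2M)}$. Put $\kappa=\nu\tau^2$ and $\varsigma=\tau^{1/10}$. Apply lemma \ref{l:defect}(1),(2) to $p$ and to pinched points $x_{\pm i}=\pm\tau e_i+O(\tau^2)$. This gives $\Phi_p(x_{\pm i})\lesssim\tau^{-1/3}$, and hence
\begin{equation}\label{e:equator}
P\{|\omega^\parallel|\ge\tau^{1/2}/2\}\le\exp(-c\kappa\tau^{-1/2}).
\end{equation}

Let $(\sigma_0,\vartheta_0)$ be the coordinates of $y_0$. Consider
\[
G(\sigma,\vartheta)=\sigma^2+S^2\big[2-\log(\cosh(\sigma-\sigma_0)-\cos(\vartheta-\vartheta_0))\big].
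\]
Smooth it inside the disk of radius $\varsigma$ around the pole, keeping it positive there, so that $|G|\lesssim\log(1/\varsigma)$ and $|\nabla^jG|\lesssim\varsigma^{-j}$. Then $G_{\sigma\sigma}+G_{\vartheta\vartheta}=2$ off that disk. Also $G\ge0$ for $|\sigma|\le1$, and $G\le-1$ for $|\sigma|\ge S-1$. Let $\chi$ be a cutoff equal to $1$ on $[0,1/4]$ and to $0$ beyond $1/2$, and put
\[
w=M_1\kappa\big(\chi(|\omega^\parallel|)G+M_2\varsigma^{-2}|\omega^\parallel|^2\big).
\]
Where $|\omega^\parallel|\le\tau^{1/2}$, we compute
\[
\frac{\cL_\xi w}{M_1\kappa}=G_{\sigma\sigma}+G_{\vartheta\vartheta}(1-|\xi^\parallel|^2)+2M_2\varsigma^{-2}|\xi^\parallel|^2+O(\varsigma^{-2}\tau^{1/2}).
\]
For a large constant $M_2$ and small $\tau$, this is positive off the disk. So $\cL_\xi w\ge-q$ for a smooth $q$ with $0\le q\lesssim M_1\kappa\varsigma^{-2}$, supported in
\[
\{|\omega^\parallel|\ge\tau^{1/2}/2\}\cup B_{y_0}(C\varsigma).
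\]
For fixed $M_1$ and small $\tau$, the bounds of proposition \ref{p:carl} hold with $B=1$.

Apply that proposition on $[-S,S]$. The left side is at least $e^{-C\kappa}$, since $w\ge0$ for $|\sigma|\le1$. We have $w\lesssim M_1\kappa\tau^{-1/5}$ everywhere, so by \eqref{e:equator} the set $\{|\omega^\parallel|\ge\tau^{1/2}/2\}$ contributes negligibly to the right side. On the rest of $I'$ we have $w\le-M_1\kappa/2$, so this part is also negligible once $M_1$ is large. What remains is
\[
P(B_{y_0}(C\varsigma))\ge\exp(-C\kappa\varsigma^{-2})\ge e^{-C\nu\varsigma}.
\]
On the other hand, $P(B_{y_0}(4C\varsigma))\le e^{C\kappa}$, and $m_p$ varies on this ball by a factor $e^{O(\nu\varsigma)}$. By \eqref{e:h}, the frequency of $y_0$ at radius $\varsigma$ is $O(\lambda\varsigma)$. The proposition follows from monotonicity, with $a=1/(40M)$.
\end{proof}

\section{Counting holes}\label{s:pack}
This section takes place in Euclidean space. Its lemma is related to the Reifenberg theorems of \cite{DT,NV1}, but it counts holes and needs no parametrization.

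Let $r_k=\rho^kr_0$. Let $Y_0\supset Y_1\supset\cdots$ be finite subsets of a ball of radius $r_0$, which are eventually empty. Let $J_k$ be a maximal $r_k$-separated subset of $Y_k$. Suppose that each pair $(x,k)$ with $x\in J_k$ carries a plane $L_{x,k}$ with $\dist(x,L_{x,k})\le2r_k$, and a number $\tau_{x,k}\ge0$. These data are \emph{coherent} if the following holds whenever $x\in J_k$, $y\in J_l$, $k\le l\le k+2$ and $|x-y|\le90r_k$: inside $B_x(200r_k)$, each of $L_{x,k}$ and $L_{y,l}$ lies within $(\tau_{x,k}+\tau_{y,l})r_k$ of the other plane.

Call $(x,k)$ a \emph{boundary pair} if some point of $L_{x,k}\cap B_x(5r_k)$ has distance greater than $r_{k+1}/10$ from $Y_{k+2}$.

\begin{Lemma}\label{l:pack}
There is $\tau_1>0$ such that, for coherent data with all $\tau_{x,k}\le\tau_1$,
\[
\sum_{\text{boundary }(x,k)}r_k^d\lesssim r_0^d+\sum_{(x,k)}\tau_{x,k}^2r_k^d .
\]
\end{Lemma}
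\begin{proof}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,10]$ and to $0$ beyond $11$. Fix a smooth radial probability density $\zeta$ on $\R^2$ supported in the unit disk. For $x\in J_k$, let $\pi$ be the projection onto $L_{x,k}$, call $\pi x$ the center, and put
\[
b_x(y)=\chi\Big(\frac{|\pi y-\pi x|}{r_k}\Big)\chi\Big(\frac{|y-\pi y|}{r_k}\Big),\qquad\zeta_x(y)=r_k^{-2}\zeta\Big(\frac{y-\pi y}{r_k}\Big).
\]
Then $b_x=1$ on $B_x(8r_k)$, and $b_x$ is supported in $B_x(18r_k)$. Order $J_k$, and define
\[
\varphi_x=b_x\prod_{x'<x}(1-b_{x'}),\qquad\chi_k=\sum_{x\in J_k}\varphi_x,\qquad g_k=\sum_{x\in J_k}\varphi_x\zeta_x .
\]
Since $\chi_k=1-\prod(1-b_x)$ equals $1$ on the support of $g_{k+2}$,
\[
\int g_k-\int g_{k+2}=\sum_{x\in J_k}F_x,\qquad F_x=\int\varphi_x(\zeta_x-g_{k+2}).
\]

The number $F_x$ is a smooth function of the planes and centers of boundedly many neighbors of $x$ in $J_k$ and $J_{k+2}$. Describe each of these planes as the graph of an affine map from $L_{x,k}$ to its normal space, and each center by its projection to $L_{x,k}$. Reflection in $L_{x,k}$ negates all the affine maps and preserves $F_x$. So $F_x$ is an even function of these maps, and
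\[
F_x=F_x^0+O\Big(r_k^d\sum_{\text{neighbors}}\tau^2\Big).
\]
Here the superscript $0$ means that the affine maps have been set to zero, and the sum includes $x$ itself. In this flat configuration we can integrate in the normal directions:
\[
F_x^0=\int_{L_{x,k}}\varphi_x^0\,(1-\chi_{k+2}^0)\ge0 .
\]

Let $(x,k)$ be a boundary pair, and let $z$ be a point as in the definition. Then $\chi_k(z)=1$, so $\varphi_{x'}(z)\gtrsim1$ for some $x'\in J_k$ within $23r_k$ of $x$. If $\tau_1$ is small, then in the flat configuration for $x'$ we have $\varphi^0_{x'}\gtrsim1$ and $\chi^0_{k+2}=0$ on a disk of radius $cr_k$ around the projection of $z$. Hence $F^0_{x'}\gtrsim r_k^d$. Each $x'$ is used a bounded number of times. Summing over $k$ and using $\int g_0+\int g_1\lesssim r_0^d$ proves the lemma.
\end{proof}

\section{The Minkowski bound and rectifiability}

\begin{proof}[Proof of \eqref{e:main}]
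We choose constants in the following order: $\theta$ small, $\eta$ small, $K_1$ large, and $A$ large. Dependence on $\theta$ is shown by a subscript. Put $r^*=r_*/K_1$.

Let $\varrho\le r^*$, and let $\mathcal Z$ be a $\varrho$-separated subset of $Z_1$ contained in a ball of radius $r^*$. Use a normal chart at the center of that ball. Define
\[
\Theta=\sup\frac{\varrho^d\,\#\{x\in\mathcal Z\cap B_{x_*}(s):\I(x,K_1s)\le\lambda\}}{\max(s,\varrho)^d\,\lambda^A},
\]
where the supremum is over all $x_*$, all $s\le r^*$ and all $\lambda\in[c_0,\Lambda]$. It is finite, and we will show that it is bounded by a constant. This gives $\varrho^d\#\mathcal Z\le C\Lambda^A(r^*)^d$. Covering $B_{x_0}(1)$ by $O((r^*)^{-n})$ balls then proves \eqref{e:main} for radii at most $r^*$, with exponent $A+200$. For larger radii that bound is trivial.

Suppose that $\Theta$ is very large in terms of all the constants above.

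\textbf{Step 1: an extremal measure.} Choose $(x_*,r_0,\lambda)$ for which the ratio is at least $\Theta/2$. Then $r_0>\varrho$. Let $\mu$ give mass $\varrho^d/(\Theta\lambda^A)$ to each point counted in the numerator. Its total mass lies in $[r_0^d/2,r_0^d]$. Put $s_*=\varrho\Theta^{-1/(2d)}$. The definition of $\Theta$ and the separation of $\mathcal Z$ give
\begin{equation}\label{e:upper}
\mu(B_x(s))\lesssim s^d\quad(s\ge s_*),\qquad\mu(B_x(\varrho))\lesssim s_*^d .
\end{equation}
Covering by balls of radius $s'/K_1$ also gives, for $\varrho\le s\le r_0$, $s'\le s$ and $t\le1$,
\begin{equation}\label{e:low}
\mu\big(B_x(100s)\cap\{\I(\cdot,s')\le t\lambda\}\big)\lesssim(K_1s/s')^n\,t^As^d .
\end{equation}

Let $r_k=\rho^kr_0$, for those $k\ge0$ with $r_k\ge\varrho$. Call a point $x$ in the support of $\mu$ \emph{high} at stage $k$ if $\I(x,r_k/K)\ge(1-\eta)\lambda$. Put $\theta_1=\theta\rho^{2d}/100$. For large $A$, \eqref{e:low} shows that in any ball of radius $100r_k$ the points that are not high have mass at most $\theta_1r_k^d$.

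\textbf{Step 2: summing the frequency drops.} Put $f_k=K\rho^k/K_1+s_*/r_k$. Since $K_1$ and $\Theta$ are large, $\sum f_k^2\le\eta$. If $x$ is high at stage $k$, let $\epsilon_k(x)^2$ be the sum of $\tau^2$ over all powers of two $\tau\in[f_k,1]$ for which $x$ is not $\tau^2$-pinched at the scale $r=r_k/\max(\tau,\tau_\lambda)$. Otherwise put $\epsilon_k(x)=0$.

For each such term, $Kr\le K_1r_0$. So $\I(x,\cdot)$ takes values in $[(1-\eta)\lambda,\lambda]$ on $[r/K,Kr]$, and the failure of pinching means that $\tau^2<W(x,r)/\lambda$. For fixed $r$, each $\tau$ occurs for at most one $k$, so the terms belonging to $r$ add up to $O(W(x,r)/\lambda)$. The scales $r$ are dyadic multiples of $r_0$. Therefore
\begin{equation}\label{e:drops}
\sum_k\epsilon_k(x)^2\lesssim\eta,\qquad\sum_{k:\,x\text{ high}}W(x,r_k)\lesssim\eta\lambda .
\end{equation}
Put
\[
e_k(x)^2=f_k^2+r_k^{-d}\int_{B_x(100r_k)}\epsilon_k^2\,d\mu .
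\]
By \eqref{e:upper} and Fubini's theorem, $\sum_k\int e_k^2\,d\mu\lesssim\eta r_0^d$.

At stage $k$, call $x$ \emph{light} if $\mu(B_x(r_k))<\theta r_k^d$, and \emph{costly} if $e_k(x)>c_\theta$, where $c_\theta$ is small. The points that are costly at some stage have total mass at most $C_\theta\eta r_0^d$.

\textbf{Step 3: planes.} Let $x$ be neither light nor costly at stage $k$. Take a power of two $\tau$ between $\theta_1^{-1/2}e_k(x)$ and twice this number. The high points of $B_x(100r_k)$ that are not $\tau^2$-pinched at scale $r_k/\max(\tau,\tau_\lambda)$ have $\epsilon_k\ge\tau$, so their mass is at most $\theta_1r_k^d$. Proposition \ref{p:plane} gives a plane $L_{x,k}$ such that
\[
\mu\{y\in B_x(100r_k):\dist(y,L_{x,k})>C_\theta e_k(x)r_k\}\le3\theta_1r_k^d .
\]
Since $x$ is not light, $\dist(x,L_{x,k})\le1.1\,r_k$.

These planes are coherent, with $\tau_{x,k}=C_\theta e_k(x)$ for a larger $C_\theta$. Indeed, let $(y,l)$ be another such pair with $k\le l\le k+2$ and $|x-y|\le90r_k$. A subset of $B_y(r_l)$ of mass at least $\theta r_l^d/2$ is within $C_\theta(e_k(x)+e_l(y))r_k$ of both planes. By \eqref{e:upper}, it does not lie in the $c\theta r_l$-neighborhood of any affine $(d-1)$-plane. So it contains the vertices of a $d$-simplex whose heights are $\gtrsim_\theta r_l$, and coherence follows. We take $c_\theta$ so small that $\tau_{x,k}\le\tau_1$.

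\textbf{Step 4: removing points.} Let $Y_0$ be the support of $\mu$, with the points that are light or costly at stage $0$ removed. Given $Y_k$, let $J_k$ be a maximal $r_k$-separated subset, and assign to each point of $Y_k$ a parent in $J_k$ within distance $r_k$. Obtain $Y_{k+1}$ from $Y_k$ by removing:
\begin{enumerate}
\item[(a)] the points that are costly at stage $k+1$;
\item[(b)] the ball $B_y(r_{k+1}/2)$, for each $y\in Y_k$ that is light at stage $k+1$ and within $r_{k+1}/4$ of the plane of its parent;
\item[(c)] the remaining points that are light at stage $k+1$.
\end{enumerate}
At the last stage every point is light, by \eqref{e:upper}. So all of the mass is eventually removed.

Since $\#J_k\cdot r_k^d\lesssim r_0^d/\theta$, inequality \eqref{e:drops} and lemma \ref{l:pack} give
\begin{equation}\label{e:bdry}
\sum_{(x,k)}\tau_{x,k}^2r_k^d\le C_\theta\eta r_0^d,\qquad\sum_{\text{boundary }(x,k)}r_k^d\lesssim(1+C_\theta\eta)r_0^d .
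\end{equation}
The sets removed in (b) and (c) on account of the children of one pair $(x,k)$ are covered by boundedly many balls $B_y(r_{k+1})$ with $y$ light. So their mass is $O(\theta r_k^d)$. In case (b), the projection of $y$ shows that $(x,k)$ is a boundary pair. Thus (b) removes total mass $O(\theta(1+C_\theta\eta)r_0^d)$. The light points at stage $0$ have mass $O(\theta r_0^d)$.

\textbf{Step 5: the points removed in (c).} Let $j\ge1$ and $\alpha=\rho^j$. Call $(x,k)$ $j$-regular if every pair $(y,l)$ with $y\in J_l\cap B_x(5r_k)$ and $k\le l\le k+j$ has the following three properties:
\begin{itemize}
\item it is not a boundary pair;
\item $\tau_{y,l}\le\alpha^2$;
\item $B_y(r_l)$ contains a point that is $\alpha$-pinched at scale $r_k$.
\end{itemize}

Suppose that $(x,k)$ is $j$-regular, and let $z\in L_{x,k}$ satisfy $|z-x|\le2r_k$. We find $x_l\in J_l$ with $|z-x_l|\le2r_l$ for $k\le l\le k+j$, starting from $x_k=x$. Given $x_k,\dots,x_l$ with $l<k+j$, coherence gives
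\[
\dist(z,L_{x_l,l})\le3\alpha^2r_k\le r_{l+1}/10 .
\]
Since $(x_l,l)$ is not a boundary pair, $z$ is within $r_{l+1}/5$ of $Y_{l+2}\subset Y_{l+1}$. This provides $x_{l+1}$. In the end, $z$ is within $3\alpha r_k$ of an $\alpha$-pinched point. The argument also shows that $j$ is bounded.

Let $\alpha_{x,k}=\rho^j$ for the largest such $j$, and $\alpha_{x,k}=1$ if there is none. If $\alpha=\alpha_{x,k}\le\alpha_0$, then proposition \ref{p:off} applies to every child $y$ of $(x,k)$ that is removed in (c). It gives $\I(y,\alpha r_k)\le\alpha^a\lambda$. By \eqref{e:low}, these children have mass $O(K_1^n\alpha^{aA-n}r_k^d)$. For large $A$ this is
\begin{equation}\label{e:c}
O(\theta\,\alpha_{x,k}^{d+5}\,r_k^d).
\end{equation}
If $\alpha_{x,k}>\alpha_0$, the same bound follows from step 4.

It remains to sum \eqref{e:c}. Write $\alpha=\alpha_{x,k}=\rho^j$. Since $(x,k)$ is not $(j+1)$-regular, one of the three properties fails for some pair $(y,l)$ with $r_l\ge\rho\alpha r_k$. If it is one of the first two, then
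\[
\alpha^{d+5}r_k^d\lesssim\rho^{l-k}\big(\mathbf 1_{\text{boundary}}(y,l)+\tau_{y,l}^2\big)r_l^d .
\]
For given $(y,l)$ and $k$, there are boundedly many possible $x$. If it is the third, consider the points of $B_y(r_l)$ that are high at stage $l$. They have mass at least $\theta r_l^d/2$, they are high at stage $k$, and they satisfy $W(\cdot,r_k)>\rho\alpha\lambda$. Thus
\[
\alpha^{d+1}r_k^d\le\frac{C_\theta}\lambda\int_{B_x(6r_k)\cap\{\text{high at stage }k\}}W(\cdot,r_k)\,d\mu .
\]
By \eqref{e:drops} and \eqref{e:bdry}, $\sum\alpha_{x,k}^{d+5}r_k^d\lesssim(1+C_\theta\eta)r_0^d$.

\textbf{Step 6.} Adding up all the removed mass gives
\[
\tfrac12r_0^d\le(C\theta+C_\theta\eta)\,r_0^d .
\]
This is false if $\theta$ is small and $\eta$ is small in terms of $\theta$. Hence $\Theta$ is bounded.
\end{proof}

For rectifiability we follow \cite{DMSV,Z}, and use the following criterion.

\begin{Theorem}[Azzam--Tolsa {\cite[Corollary 1.3]{AT}}]\label{t:AT}
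Let $E\subset\R^n$ be a Borel set with $\mathcal H^d(E)<\infty$, let $\mu=\mathcal H^d|_E$, and put
\[
\beta(x,s)^2=\inf_Ls^{-d-2}\int_{B_x(s)}\dist(y,L)^2\,d\mu(y).
\]
If $\int_0^1\beta(x,s)^2\,ds/s<\infty$ for $\mu$-almost every $x$, then $E$ is $d$-rectifiable.
\end{Theorem}

\begin{proof}[End of the proof of theorem \ref{main}]
Constants may now depend on $\Lambda$. Let $E$ be a compact part of $Z_1$ contained in a small chart. By \eqref{e:main} on smaller balls, $\mu=\mathcal H^d|_E$ satisfies $\mu(B_x(s))\lesssim s^d$.

Fix a small ball $B$ of radius $s$ that meets $E$, and put $r=Cs$ with $C$ large. Choose $p\in E\cap B$ at which $W(\cdot,r)$ is at most twice its infimum over $E\cap B$. We claim that there is a plane $L$ with
\[
\dist(x,L)^2\lesssim s^2W(x,r)\qquad\text{for all }x\in E\cap B .
\]
Only points where $W$ is small matter. Each such point is pinched at the level $\I(x,Kr)$, and their weights $m_x$ are comparable. Consider the quadratic form
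\[
\mathcal Q(v)=\min_{b\in\R}\|\nabla_vu-bu\|^2_{L^2(m_p)} .
\]
The minimizing $b$ is linear in $v$, so lemma \ref{l:nondeg} shows that the two largest eigenvalues of $\mathcal Q$ are $\gtrsim1$. By \eqref{e:homog}, $\mathcal Q(x)\lesssim W(x,r)+W(p,r)$. The span of the remaining $d$ eigenvectors is the required plane.

The claim, Fubini's theorem and the monotonicity of $\I$ give, for small $s_0$,
\[
\iint_0^{s_0}\beta(x,s)^2\,\frac{ds}s\,d\mu(x)\lesssim\iint_0^{s_0}W(y,Cs)\,\frac{ds}s\,d\mu(y)<\infty .
\]
Theorem \ref{t:AT} shows that $E$ is rectifiable. Countably many such sets cover $Z$.
\end{proof}

\end{document}
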